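\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mZ}{\mathcal{Z}}

\begin{document}
\title[Blow-up for the supercritical generalized KdV equations]
{Self-similar blow-up for the generalized KdV equations
with every $L^2$-supercritical power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every power $p>5$, the focusing generalized KdV equation
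has solutions which start from smooth compactly supported data and blow up in
finite time. Earlier results on blow-up in $H^1(\R)$ cover $p=5$ and powers
sufficiently close to $5$.
\par
The main step is to construct infinitely many positive self-similar profiles of
finite energy by a shooting argument. We then show that each profile is
asymptotically stable, up to finite codimension, in the energy space.
It follows that data which blow up in an arbitrarily short time are dense
in $L^2(\R)$.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
This article is concerned with singularities of solutions to the generalized
KdV equations
\begin{equation}
\label{eq:gKdV}
\pd_tu+\pd_x^3u+\pd_xf(u)=0\quad\text{for $t>0$ and $x\in\R$,}
\end{equation}
where $f(u)=|u|^{p-1}u$ or $f(u)=|u|^p$. These two choices include $f(u)=u^p$
for every integer $p\ge2$. Eq.~\eqref{eq:gKdV} has solitary waves
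$\varphi_c(x-ct)$, $c>0$, where $\varphi_c\in H^1(\R)$ is the positive even
solution of $\varphi_c''-c\varphi_c+\varphi_c^p=0$. The flow conserves the
$L^2$-norm and the Hamiltonian
$$E(u)=\int_\R\Bigl(\frac12(\pd_xu)^2-F(u)\Bigr)\,dx\,,\quad
F(u)=\int_0^uf(s)\,ds\,,$$
and it commutes with the scaling
$$u(t,x)\mapsto\lambda^\al u(\lambda^3t,\lambda x)\,,\quad \al=\frac{2}{p-1}\,.$$
The Cauchy problem is locally well-posed in $H^1(\R)$ by Kenig, Ponce and Vega
(\cite{KPV2}).
\par
If $p<5$, then all $H^1$-solutions are global and the solitary waves are
orbitally stable (see \cite{BSS}). Their asymptotic stability was studied by
Pego and Weinstein (\cite{PW}) and by Martel and Merle (\cite{MM1}). For $p=2$,
Merle and Vega (\cite{MV}) proved stability in $L^2(\R)$. Mizumachi and Tzvetkov
(\cite{MT}) derived the latter result from linear decay and Kato's smoothing
effect (\cite{K}), with no use of integrability.
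\par
If $p>5$, then the solitary waves are unstable (\cite{BSS}), and the basic
question is whether solutions remain regular at all. The computations of Bona,
Dougalis, Karakashian and McKinney (\cite{BDKM}) and later ones (\cite{DM,KP})
indicate that they do not. They also indicate that the singularity is
described by a self-similar solution
\begin{equation}
\label{eq:ss}
\ell(t)^{-\al}V\bigl(x/\ell(t)\bigr)\,,\quad \ell(t)=\{3(T-t)\}^{1/3}\,,
\end{equation}
whose profile satisfies
\begin{equation}
\label{eq:V}
V'''+yV'+\al V+f(V)'=0\quad\text{for $y\in\R$.}
\end{equation}
In contrast with the nonlinear Schr\"odinger equation, no virial identity is
known to force blow-up for \eqref{eq:gKdV}.
\par
In the critical case $p=5$, blow-up was proved by Merle (\cite{Me}) and by
Martel and Merle (\cite{MM2}); see also \cite{MMR}. In the supercritical case,
Bona and Weissler (\cite{BW}) found solutions of \eqref{eq:V} with a slowly
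decaying oscillatory tail, which do not have finite energy. Koch (\cite{Ko})
constructed profiles of finite energy for $p$ sufficiently close to $5$ by
bifurcation from the solitary wave. Lan (\cite{La}) used them to obtain an open
set of $H^1$-solutions which blow up, again for $p$ sufficiently close to $5$.
Both works depend on the smallness of $p-5$. To our knowledge, the existence of
an $H^1$-solution which blows up has been open for all other $p>5$, and in
particular for every integer $p\ge6$. We settle this problem.

\begin{thm}
\label{thm:1}
Let $p>5$, $0\le s<\frac12-\al$, $u_0\in H^1(\R)$ and $\eps>0$. Then there
exists $\psi\in C_0^\infty((-\eps,\eps))$ with $\|\psi\|_{H^s}<\eps$ such that
the $H^1$-solution of \eqref{eq:gKdV} with $u(0)=u_0+\psi$ blows up at a time
$T\in(0,\eps)$. Moreover,
$$(T-t)^{\frac{p+3}{6(p-1)}}\|\pd_xu(t)\|_{L^2}\quad\text{and}\quad
(T-t)^{\frac{2}{3(p-1)}}\|u(t)\|_{L^\infty}$$
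have finite positive limits as $t\uparrow T$.
\end{thm}
\begin{rem}
The choice $u_0=0$ gives blow-up from data in $C_0^\infty(\R)$. The choice
$u_0=\varphi_c$ shows how badly the $L^2$-stability of \cite{MV,MT} fails for
$p>5$.
\end{rem}

Theorem~\ref{thm:1} follows from the next two results. The first one provides
the profiles.
\begin{thm}
\label{thm:2}
Let $p>5$. Then \eqref{eq:V} has infinitely many positive solutions
$V\in C^\infty(\R)$ such that $|y|^\al V(y)$ has positive limits as
$y\to\pm\infty$ and
\begin{equation}
\label{eq:Vdecay}
|V^{(j)}(y)|\le C_j\la y\ra^{-\al-j}\quad\text{for $j\ge0$ and $y\in\R$.}
\end{equation}
They satisfy $E(V)=0$.
\end{thm}
Since $\al<1/2$, these profiles are not square integrable. They belong to the
energy space
$$X=\{u\in L^{p+1}(\R)\mid \pd_xu\in L^2(\R)\}\,,\quad
\|u\|_X=\|u\|_{L^{p+1}}+\|\pd_xu\|_{L^2}\,.$$
We have $H^1(\R)\subset X\subset L^\infty(\R)$, and $C_0^\infty(\R)$ is dense in
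$X$. Eq.~\eqref{eq:gKdV} is locally well-posed in $X$
(Lemma~\ref{lem:lwp}). The second result says that every profile is
asymptotically stable in $X$ up to finite codimension.
\begin{thm}
\label{thm:3}
Let $p>5$ and let $V$ be a positive solution of \eqref{eq:V} satisfying
\eqref{eq:Vdecay}. Then there exist positive constants $\delta$, $b$, $C$,
a finite dimensional subspace $Z$ of $C_0^\infty(\R)$ and a $C^1$-mapping
$\zeta:\{v\in X\mid \|v\|_X<\delta\}\to Z$ with $\|\zeta(v)\|_X\le C\|v\|_X$
which have the following property. If $\|v_0\|_X<\delta$, then the solution of
\eqref{eq:gKdV} with $u(0)=V+v_0+\zeta(v_0)$ exists on $[0,1/3)$ and
\begin{equation}
\label{eq:conv}
\left\|\ell(t)^\al u(t,\ell(t)\,\cdot)-V\right\|_X\le C\ell(t)^b\|v_0\|_X\,,
\quad \ell(t)=(1-3t)^{1/3}\,.
\end{equation}
\end{thm}
\begin{rem}
Translations in $x$ and $t$ account for two unstable directions. We do not
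decide whether there are others, so that Theorem~\ref{thm:3} does not give an
open set of data as \cite{La} does for $p$ near $5$. Nor do we prove that
$H^1$-small perturbations of $\varphi_c$ can blow up.
\end{rem}

Let us explain the proof of Theorem~\ref{thm:2}, which uses neither a small
parameter in the equation nor numerical computation. For each $A>0$, there is a
solution of \eqref{eq:V} which behaves like $Ay^{-\al}$ and does not oscillate as
$y\to\infty$. We follow it toward $y=-\infty$. The key fact is that its first
zero, if any, is simple for every $A$. This comes from the balance laws for mass,
momentum and energy together with a sharp inequality of Hardy type
(Section~\ref{sec:zero}). For large $A$, the solution is caught in a potential
well and has no zero (Section~\ref{sec:trap}). On the other hand, a solution which
forms an isolated peak far to the left must vanish, because $E(\varphi_1)>0$ for
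$p>5$ (Section~\ref{sec:decay}). The profiles are found at the end points of
the intervals of $A$ on which the solution has a zero (Section~\ref{sec:shoot}).
\par
For Theorem~\ref{thm:3}, we follow the principle of \cite{PW,MT}: we work in a
norm in which the free flow decays, and we recover the lost derivative by local
smoothing. Here the decay comes from the dilation instead of an exponential
weight. Truncating a self-similar solution by means of stability up to finite
codimension is a known device for other equations (see e.g.~\cite{CRS,MRRS}).
The discrete renormalization is in the spirit of \cite{BKL}.
\par
We close this section with some notation. We put $\la y\ra=(1+y^2)^{1/2}$. Both
$a\lesssim b$ and $a=O(b)$ stand for a bound by a constant multiple of $b$, and
$a\simeq b$ stands for $a\lesssim b\lesssim a$. Constants may always depend on $p$.
From now on $p>5$, so that
$$0<\al<\tfrac12\,,\quad \al(p-1)=2\,,\quad \al(p+1)=2+2\al\,.$$

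\section{Non-oscillatory solutions of the profile equation}
\label{sec:ode}
In this section, we introduce the family of solutions used for shooting.
Since we look for positive profiles, we may take $f(u)=|u|^{p-1}u$ in
Sections~\ref{sec:ode}--\ref{sec:shoot}. Let $U(r)=V(-r)$. Then \eqref{eq:V} reads
\begin{equation}
\label{eq:U}
U'''+(f'(U)-r)U'=\al U\,.
\end{equation}
With a solution $U$ we associate the functions
\begin{gather}
\label{eq:Wm}
W=U''+f(U)\,,\quad m=rU-W\,,\\
\label{eq:h}
h=\tfrac12(U')^2+F(U)-\tfrac12rU^2+mU\,,\\
\label{eq:k}
k=\tfrac12W^2-r\left\{\tfrac12(U')^2+F(U)\right\}-\al UU'
=\tfrac12m^2-rh-\al UU'\,.
\end{gather}
Eq.~\eqref{eq:U} says that $W'=rU'+\al U$, and a direct computation gives
\begin{equation}
\label{eq:laws}
m'=(1-\al)U\,,\quad h'=\left(\tfrac12-\al\right)U^2\,,\quad
k'=(1+2\al)\left\{F(U)-\tfrac12(U')^2\right\}\,.
\end{equation}
These are the conservation laws of \eqref{eq:gKdV} for $\int u$, $\int u^2$ and
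$E(u)$, written for \eqref{eq:ss}.
\par
Every solution of \eqref{eq:U} is global. Indeed, on a bounded interval,
\eqref{eq:h} gives $(U')^2+U^2\lesssim1+|h|+m^2$, and the right hand side remains
bounded by \eqref{eq:laws} and Gronwall's inequality.

\begin{lmm}
\label{lem:UA}
There exists a family $\{U_A\}_{A\ge0}$ of solutions to \eqref{eq:U} such that
$U_0=0$, $(U_A,U_A',U_A'')(r)$ is continuous in $(A,r)$, and for $A>0$ and $j\ge0$,
\begin{equation}
\label{eq:UA}
\pd_r^j\left(U_A(r)-A|r|^{-\al}\right)=O(|r|^{-\al-3-j})
\quad\text{as $r\to-\infty$.}
\end{equation}
For $j=0$, this estimate is uniform for $A$ in bounded sets.
\end{lmm}
\begin{proof}
We work with $V(y)$ for large $y$ and let $A$ range over a bounded set.
Let $n\ge2$. Since $(y\pd_y+\al)y^{-\al-3j}=-3jy^{-\al-3j}$, we can successively
determine polynomials $c_j$ in $A^{p-1}$ so that
$$V_n=Ay^{-\al}\Bigl(1+\sum_{j=1}^nc_jy^{-3j}\Bigr)$$
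satisfies \eqref{eq:V} up to an error $\rho_n=O(y^{-\al-3n-3})$. Then $V=V_n+v$ is
a solution if and only if
$$v'''+yv'=g:=-\al v-\rho_n-\{f(V_n+v)-f(V_n)\}'\,.$$
The vector $\eta=(v+v''/y,\,v'/\sqrt y,\,v''/y)$ satisfies
$$\eta'=\sqrt y\,(0,\eta_3,-\eta_2)+H(y,\eta)\,,\quad
H=y^{-1}(g-\eta_3,\,-\eta_2/2,\,g-\eta_3)\,.$$
The first term generates rotations $\Omega(y,s)$ of $\R^3$. On the set
$|\eta|\le y^{-3n}$, the term $f'(V)V'$ has Lipschitz constant $O(y^{-3/2})$
in $\eta$. Hence $H$ has Lipschitz constant at most $3/y$ for large $y$, and
$H(y,0)=O(y^{-3n-4})$. It follows that
$$\eta\mapsto-\int_y^\infty\Omega(y,s)H(s,\eta(s))\,ds$$
is a contraction on the ball $\sup_{y\ge y_0}y^{3n}|\eta(y)|\le1$ for every
sufficiently large $y_0$. Its fixed point is continuous in $A$ and vanishes for
$A=0$.
\par
The solution obtained with $n+1$ belongs to the ball for $n$ if $y_0$ is large.
Thus $V$ does not depend on $n$. Each derivative of $v$ costs at most a fixed
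power of $y$ by the equation, and $n$ is arbitrary. This proves \eqref{eq:UA}.
\end{proof}

\section{Simplicity of the first zero}
\label{sec:zero}
In this section, we show that $U_A$ cannot touch zero tangentially. At such a
point we would have $m=-U''<0$, and so we study the region where $m$ is negative.
\begin{prp}
\label{prop:zero}
Let $A>0$ and $U=U_A$. Then there exists $r_1\in\R$ such that $U>0$ on
$(-\infty,r_1)$ and $m(r_1)=0$.
\end{prp}
\begin{proof}
Let
$$q=mU-2h=UW-(U')^2-2F(U)=UU''-(U')^2+(p-1)F(U)\,.$$
By \eqref{eq:UA}, we have $U>0$, $m<0$ and $q>0$ near $r=-\infty$. Let
$(-\infty,r_1)$ be the maximal interval on which these three inequalities hold,
and let $\theta=2h/m$ there. Since $q=|m|(\theta-U)$, we have $\theta>U$.
By \eqref{eq:laws},
\begin{equation}
\label{eq:theta}
|m|'=-(1-\al)U\,,\quad
\theta'=\frac{U}{|m|}\{(1-\al)\theta-(1-2\al)U\}\ge\frac{\al U\theta}{|m|}\,.
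\end{equation}
Hence $\theta$ and $\theta|m|^{\al/(1-\al)}$ are nondecreasing.
\par
Suppose that $r_1=\infty$. By \eqref{eq:h}, we have $|m|\theta\le rU^2+2|m|U$.
For $r\ge1$, $\theta$ is bounded away from $0$ and $|m|$ is bounded, so that
$U\gtrsim(|m|/r)^{1/2}$. Thus $-(|m|^{1/2})'\gtrsim r^{-1/2}$ on $[1,\infty)$,
which is impossible. Therefore $r_1<\infty$.
\par
Suppose next that $m(r_1)<0$. Then $h(r_1)<0$ because $\theta(r_1)>0$, and
$U(r_1)\ne0$ by \eqref{eq:h}. Hence $q(r_1)=0$. Let
$$U_1=U(r_1)=\theta(r_1)\,,\quad n=|m(r_1)|/U_1\,.$$
We will obtain a contradiction by estimating $\int_{-\infty}^{r_1}(U')^2\,dr$ from
above and from below.
\par
By \eqref{eq:theta} and the identity $(p-1)(1-\al)-p(1-2\al)=1+2\al$,
$$(|m|\theta^p)'=U\theta^{p-1}\{(p-1)(1-\al)\theta-p(1-2\al)U\}
>(1+2\al)U^{p+1}\quad\text{for $r<r_1$.}$$
Both $|m|\theta^p$ and $k$ tend to $0$ as $r\to-\infty$ by \eqref{eq:UA}.
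Integrating the last equation of \eqref{eq:laws}, we find
$$k(r_1)<nF(U_1)-\frac{1+2\al}{2}\int_{-\infty}^{r_1}(U')^2\,dr\,.$$
At $r=r_1$ we have $2h=mU$ and $UW=(U')^2+2F(U)$. So \eqref{eq:k} gives
$$k(r_1)=\frac{|m|W}{2}-\al U_1U'=nF(U_1)+\frac n2(U')^2-\al U_1U'
\ge nF(U_1)-\frac{\al^2U_1^2}{2n}\,.$$
Consequently,
\begin{equation}
\label{eq:upper}
\int_{-\infty}^{r_1}(U')^2\,dr<\frac{\al^2U_1^2}{(1+2\al)n}\,.
\end{equation}
\par
For the lower bound, we compare $U$ and $m$ with
$$\bar U=U_1\Bigl(1+\frac{r_1-r}{n}\Bigr)^{-\al}\,,\quad
\bar m=-nU_1\Bigl(1+\frac{r_1-r}{n}\Bigr)^{1-\al}\,.$$
They satisfy $\bar m'=(1-\al)\bar U$ and agree with $U$ and $m$ at $r_1$.
By the monotonicity of $\theta|m|^{\al/(1-\al)}$,
$$-\bigl(|m|^{1/(1-\al)}\bigr)'=U|m|^{\al/(1-\al)}
\le U_1|m(r_1)|^{\al/(1-\al)}=-\bigl(|\bar m|^{1/(1-\al)}\bigr)'
\quad\text{for $r<r_1$.}$$
Thus $|m|\le|\bar m|$, that is, $m\ge\bar m$. Since $\bar U'''>0$, two
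integrations by parts yield
$$\int_{-\infty}^{r_1}\bar U'(U-\bar U)'\,dr
=\frac{1}{1-\al}\int_{-\infty}^{r_1}\bar U'''(m-\bar m)\,dr\ge0\,.$$
Here the boundary terms vanish at $r_1$ and are $O(|r|^{-1-2\al})$ at $-\infty$.
It follows that
$$\int_{-\infty}^{r_1}(U')^2\,dr\ge\int_{-\infty}^{r_1}(\bar U')^2\,dr
=\frac{\al^2U_1^2}{(1+2\al)n}\,,$$
which contradicts \eqref{eq:upper}. Hence $m(r_1)=0$.
\end{proof}

Let $\mZ$ be the set of $A>0$ for which $U_A$ has a zero. For $A\in\mZ$, let
$z(A)$ be the smallest zero of $U_A$.
\begin{crl}
\label{cor:open}
We have $U_A'(z(A))<0$ for $A\in\mZ$. The set $\mZ$ is open and $z$ is
continuous on $\mZ$.
\end{crl}
\begin{proof}
Since $m$ increases on $(-\infty,z(A))$, Proposition~\ref{prop:zero} gives
$U_A''(z(A))=-m(z(A))\le0$. If $U_A'(z(A))=0$, then also $U_A''(z(A))\ge0$,
because $U_A>0$ to the left of $z(A)$. Then $U_A\equiv0$ by uniqueness for
\eqref{eq:U}, which is false. The remaining assertions follow from
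Lemma~\ref{lem:UA}.
\end{proof}

\section{Trapping in the potential well}
\label{sec:trap}
Let $G(s)=F(s)-rs^2/2+ms$. Then $U''=-G'(U)$ and $h=(U')^2/2+G(U)$, so that $U$
moves in a potential which depends on $r$. In this section, we show that a
solution which comes close to the bottom of a deep well of $G$ never leaves it.
\begin{lmm}
\label{lem:trap}
There exists $\eps>0$ with the following property. Suppose that a solution $U$ of
\eqref{eq:U} satisfies at $r=r_0$
\begin{equation}
\label{eq:trap}
U>0\,,\quad \Lambda:=f'(U)>\frac1\eps\,,\quad -4<\frac{r_0}{\Lambda}<\frac12\,,
\quad |U'|<\eps\Lambda^{1/2}U\,,\quad |U''|<\eps\Lambda U\,.
\end{equation}
Then $U>0$ on $[r_0,\infty)$.
\end{lmm}
\begin{proof}
At $r=r_0$, we have $G''(U)\ge\Lambda/2$ and $|G'(U)|<\eps\Lambda U$. Hence $G$ has
a nondegenerate local minimum at a point $\sigma=(1+O(\eps))U$. We continue
$\sigma(r)$ as a root of $f(\sigma)-r\sigma+m=0$ and put
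$$w=U-\sigma\,,\quad a=f'(\sigma)-r\,,\quad \nu=\frac{r}{f'(\sigma)}\,,\quad
e=h-G(\sigma)\,,\quad \omega=\frac{e}{\sigma^{p+1}}\,,\quad
\mu=\sigma^{-3(p-1)/2}\,.$$
Let $\delta$ be small and $\eps\ll\delta$. Let $I$ be the maximal interval starting
at $r_0$ on which
\begin{equation}
\label{eq:boot}
-5<\nu<\tfrac23\,,\quad |w|<\delta\sigma\,,\quad \omega<\delta^2\,.
\end{equation}
Implicit constants below depend only on $p$. On $I$ we have
$a\simeq\sigma^{p-1}$ and
\begin{equation}
\label{eq:e}
e=\tfrac12(U')^2+\tfrac12aw^2+O(a|w|^3/\sigma)\,,\quad
|w|+a^{-1/2}|U'|\lesssim\sigma\omega^{1/2}\,.
\end{equation}
By \eqref{eq:laws},
\begin{equation}
\label{eq:sigma-e}
a\sigma'=\al\sigma-(1-\al)w\,,\quad
e'=-\al\sigma w+\left(\tfrac12-\al\right)w^2\,.
\end{equation}
In particular, $\sigma$ increases and $a'=O(1)$. Let $\tau=\int_{r_0}^rdr/a$ and
denote $d/d\tau$ by a dot. Then
\begin{equation}
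\label{eq:slow}
\dot\sigma/\sigma=\al+O(\delta)\,,\quad \dot\mu/\mu=-3+O(\delta)\,,\quad
\dot\nu=1-3\nu+O(\delta)\,.
\end{equation}
\par
To remove the oscillatory part of $e'$, let
$$\tilde e=e+\Bigl(\frac{\beta w}{2}-\al\sigma\Bigr)\frac{U'}{a}\,,\quad
\beta=\frac12-\al+\frac{1}{1-\nu}\,.$$
We have $U''=-aw-f''(\sigma)w^2/2+O(a|w|^3/\sigma^2)$ and
$\al\sigma f''(\sigma)/(2a)=1/(1-\nu)$. Together with \eqref{eq:sigma-e}, this gives
$$\tilde e'=\frac{\beta}{2a}\left\{(U')^2+aw^2\right\}
+O\Bigl(\frac{|w|^3}{\sigma}+\frac{\sigma|U'|}{a^2}\Bigr)\,.$$
By \eqref{eq:e} and \eqref{eq:slow}, the function
$\tilde\omega=\tilde e/\sigma^{p+1}$ satisfies
$$\tilde\omega=\omega+O(\mu\omega^{1/2})\,,\quad
\frac{d\tilde\omega}{d\tau}=(\beta-2-2\al)\omega+O(\delta\omega+\mu\omega^{1/2})\,.$$
Let $\mN=\tilde\omega+K\mu^2$ with a large constant $K$. Then
$\mN\simeq\omega+K\mu^2$ and
\begin{equation}
\label{eq:N}
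\dot\mN\le(\beta-2-2\al)\omega-5K\mu^2+C(\delta+K^{-1/2})\mN\,.
\end{equation}
\par
At $\nu=1/3$ we have $\beta-2-2\al=-3\al$. Fix a small $\delta_1>0$ such that
$\beta-2-2\al\le-2\al$ for $|\nu-1/3|\le\delta_1$. Then fix $K$ large and
$\delta\ll\delta_1$ so that \eqref{eq:N} gives $\dot\mN\le0$ for such $\nu$.
By \eqref{eq:slow}, $\nu$ stays in $[-9/2,3/5]$, and $|\nu-1/3|\le\delta_1$ for
$\tau\ge\tau_0$, where $\tau_0$ does not depend on $\eps$. Since
$\dot\mN\le C\mN$ on all of $I$, we obtain
$\mN\le e^{C\tau_0}\mN(r_0)\lesssim\eps^2$ on $I$. If $\eps$ is small, none of the
inequalities \eqref{eq:boot} can become an equality. Hence $I=[r_0,\infty)$, and
$U>0$ there.
\end{proof}

Our first application concerns large $A$.
\begin{lmm}
\label{lem:large}
The set $\mZ$ is bounded.
\end{lmm}
\begin{proof}
Let $U=U_A$, $a=f'(U)-r$ and $\Gamma=\frac12(U'')^2+\frac12a(U')^2-\al UU'$.
By \eqref{eq:U},
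$$\Gamma'=\tfrac12\left\{f''(U)U'-1-2\al\right\}(U')^2\,,$$
and $\Gamma<0$ near $-\infty$ by \eqref{eq:UA}. Let $(-\infty,r_0)$ be the maximal
interval on which $\Gamma<0$ and $3f'(U)<-r$. There $U$ cannot vanish, and
\begin{equation}
\label{eq:Gamma}
0<U'<2\al U/a\,,\quad |U''|\le\al Ua^{-1/2}\,.
\end{equation}
Thus $f''(U)U'<4f'(U)/a<1$ and $\Gamma$ decreases. It follows that
$3f'(U(r_0))=-r_0>0$. By \eqref{eq:Gamma}, condition \eqref{eq:trap} holds at $r_0$
if $|r_0|$ is large. So it suffices to show that $|r_0|\to\infty$ as $A\to\infty$.
\par
For $r\le r_2:=\min\{r_0,-1\}$, we have $|U''|\le\al U|r|^{-1/2}$ and
$U^{p-1}\le|r|/(3p)$. Hence $-m=|r|U+W$ lies between $|r|U/2$ and $2|r|U$, and
$$\left\{\log\left(|m||r|^{\al-1}\right)\right\}'=\frac{(1-\al)W}{|r||m|}
\ge-|r|^{-5/2}\,.$$
Since $|m||r|^{\al-1}\to A$ as $r\to-\infty$, we conclude that
$A\lesssim|r_2|^\al U(r_2)\lesssim|r_2|^{3\al/2}$.
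\end{proof}

The next lemma shows that a positive solution can be almost at rest at a large $r$
only near a nondegenerate critical point of $G$.
\begin{lmm}
\label{lem:rest}
Let $r_0\ge0$ and $R_j\to\infty$. Let $U_j$ be solutions of \eqref{eq:U} such that
$U_j>0$ and $m_j\ge0$ on $[r_0,R_j]$, and
$|U_j'(R_j)|+|U_j''(R_j)|=O(R_j^{\al/2})$. Then along a subsequence, either $U_j$
satisfies \eqref{eq:trap} at $R_j$, or
\begin{equation}
\label{eq:saddle}
\lim_{j\to\infty}f'(U_j(R_j))/R_j<1\,.
\end{equation}
\end{lmm}
\begin{proof}
Since $m_j\ge0$, we have $U_j^p\le rU_j-U_j''$. So we may assume that
$R_j^{-\al/2}U_j(R_j)$ has a limit $v\ge0$. Then $h_j(R_j)\lesssim R_j^{1+\al}$.
Since $h_j$ increases, \eqref{eq:h} shows that $U_j\lesssim R_j^{\al/2}$ on
$[r_0,R_j]$. Hence the functions $M_j(\xi)=R_j^{-1-\al/2}m_j(R_j\xi)$ are uniformly
bounded and uniformly Lipschitz on $[r_0/R_j,1]$. We may assume that they converge
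locally uniformly on $(0,1]$ to a function $M$, and $M(1)=v-v^p$.
\par
Let $\sigma(r)=(3r/p)^{1/(p-1)}$. By convexity, $U_j^p\ge3rU_j-(p-1)\sigma(r)^p$,
that is,
$$U_j''+2rU_j+m_j\le(p-1)\sigma(r)^p\,.$$
Substitute $U_j=m_j'/(1-\al)$ and rescale. The first term becomes
$R_j^{-3}M_j'''/(1-\al)$, which tends to $0$ in the sense of distributions. Thus
$$\frac{2\xi}{1-\al}M'+M\le(p-1)\sigma(\xi)^p\quad\text{on $(0,1)$.}$$
Equality holds for $\bar M=\xi\sigma-\sigma^p=(p/3-1)\sigma^p$. So
$\xi^{(1-\al)/2}(M-\bar M)$ is nonincreasing, and it tends to $0$ as $\xi\to0$.
Therefore $v-v^p\le\sigma(1)-\sigma(1)^p$.
\par
The function $s-s^p$ is strictly decreasing where $f'(s)\ge1$, and
$f'(\sigma(1))=3$. Hence $f'(v)<1$ or $f'(v)\ge3$. The former is
\eqref{eq:saddle}, and the latter implies \eqref{eq:trap} at $R_j$ for large $j$.
\end{proof}

\section{The decay estimate of $U$}
\label{sec:decay}
In this section, we study positive solutions in the region $f'(U)<r/4$, where the
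maximum principle is available. Let
$$\mS=\{0\}\cup\{A>0\mid A\notin\mZ\text{ and $f'(U_A(r))<r/4$ for all large $r$}\}\,.$$
\begin{lmm}
\label{lem:decay}
Let $r_0\ge2$, $K>0$ and $r_0+2\le R\le\infty$. Suppose that $U$ is a solution of
\eqref{eq:U} such that $|m(r_0)|\le K$, and that $U>0$ and $f'(U)<r/4$ on
$[r_0,R)$. Then
\begin{gather}
\label{eq:decay1}
|m|\lesssim r^{1-\al/2}\quad\text{on $[r_0,R)$,}\qquad
U\lesssim r^{-\al/2}\quad\text{on $[r_0,R-1)$,}\\
\label{eq:decay2}
U\lesssim R^{-\al/2}+R^{\al/2}e^{-\sqrt R(R-r)/2}
\quad\text{on $[R-1,R]$ if $R<\infty$,}
\end{gather}
with constants depending only on $p$, $r_0$ and $K$.
\end{lmm}
\begin{proof}
On $[r_0,R)$, we have $0<m'\le U\le r^{\al/2}$ and
$$-U''+(r-U^{p-1})U=m\,,\quad r-U^{p-1}\ge(1-\al/8)r\,.$$
Lemma~\ref{lem:max} in Section~\ref{sec:ap}, applied on $[r-1,r+1]$, gives
\begin{equation}
\label{eq:decay3}
U(r)\le\frac{|m(r)|}{(1-\al/8)(r-1)}+Cr^{\al/2-1}\quad\text{for $r_0+1\le r<R-1$.}
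\end{equation}
Since $1-\al<(1-\al/2)(1-\al/8)$, it follows that
$|m'|\le(1-\al/2)|m|/r+Cr^{\al/2-1}$ if in addition $r$ is large. Thus
$(r^{\al/2-1}|m|)'\lesssim r^{\al-2}$, which is integrable. This proves the bound
for $m$, and the bound for $U$ follows from \eqref{eq:decay3}. Applying
Lemma~\ref{lem:max} on $[R-2,R]$, we obtain \eqref{eq:decay2}.
\end{proof}

\begin{lmm}
\label{lem:profile}
Let $A\in\mS\setminus\{0\}$ and $U=U_A$. Then as $r\to\infty$, $r^\al U(r)$ has a
positive limit and $U^{(j)}(r)=O(r^{-\al-j})$ for every $j\ge0$.
\end{lmm}
\begin{proof}
For $j\ge1$, the function $g_j=U^{(j)}$ satisfies
\begin{equation}
\label{eq:gj}
-g_j''+(r-f'(U))g_j=-(\al+j-1)g_{j-1}+\bigl\{(U^p)^{(j)}-f'(U)g_j\bigr\}\,,
\end{equation}
where $g_0=U$. The right hand side contains only derivatives of order less than
$j$. By \eqref{eq:decay1} and \eqref{eq:Wm}, $U''$ and hence $U'$ grow at most
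polynomially. Applying Lemma~\ref{lem:max} to \eqref{eq:gj} on $[r-1,r+1]$, we find
$U'=O(r^{-1-\al/2})$ and then $U''=O(r^{-2-\al/2})$. Thus $W=O(r^{-1-\al/2})$.
\par
Since $(r^{\al-1}m)'=(1-\al)r^{\al-2}W$, there exists $B\in\R$ such that
$m=Br^{1-\al}+O(r^{-1-\al/2})$. By Proposition~\ref{prop:zero}, $m$ is positive and
increasing for large $r$. Hence $B>0$, and $r^\al U=r^{\al-1}(m+W)\to B$. Now all
$g_j$ grow at most polynomially by \eqref{eq:U}, and $g_j=O(r^{-\al-j})$ follows by
induction from \eqref{eq:gj} and Lemma~\ref{lem:max}.
\end{proof}

Next we show that a positive solution cannot leave the region $f'(U)<r/4$ after a
long stay. The reason is that
\begin{equation}
\label{eq:Ephi}
E(\varphi_1)=\frac{p-5}{2(p+3)}\|\varphi_1\|_{L^2}^2>0\,.
\end{equation}
\begin{prp}
\label{prop:peak}
Every $B\in\mS$ has a neighborhood in $[0,\infty)$ which is contained in
$\mS\cup\mZ$.
\end{prp}
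\begin{proof}
Choose $r_0\ge2$ so that $f'(U_B)<r/4$ on $[r_0,\infty)$. Suppose that $A_j\to B$
and $A_j\notin\mS\cup\mZ$. Then $U_{A_j}>0$ on $\R$, and for large $j$ there is a
first point $R_j>r_0$ at which $f'(U_{A_j})=r/4$. By continuity in $A$, we have
$R_j\to\infty$, and Lemma~\ref{lem:decay} applies uniformly in $j$. We drop the
index $j$.
\par
The functions $v(\xi)=R^{-\al/2}U(R+\xi/\sqrt R)$ and
$M(\xi)=R^{-1-\al/2}m(R+\xi/\sqrt R)$ satisfy
$$v''=(1+R^{-3/2}\xi)v-v^p-M\,,\quad M'=(1-\al)R^{-3/2}v\,,\quad
f'(v(0))=\tfrac14\,,\quad M(0)\to0\,.$$
Since $v$ and $v''$ are bounded on $[-1,0]$, so is $v'(0)$. Hence a subsequence
converges in $C^2_{loc}(\R)$ to a nonzero nonnegative solution of $v''=v-v^p$.
By \eqref{eq:decay2}, the limit decays as $\xi\to-\infty$. So it is a translate of
$\varphi_1$.
\par
Since $U=O(1)$ on $[R-1,R-1/2]$, the mean value theorem gives a point $r_-$ in this
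interval with $U''(r_-)=O(1)$. At that point,
$k\le W^2/2+\al^2U^2/(2r)\lesssim1$ by \eqref{eq:k}. Let $r_+=R+L/\sqrt R$.
By \eqref{eq:laws} and \eqref{eq:decay2},
$$k(r_+)\le C+(1+2\al)R^{\al+1/2}
\Bigl\{\int_{-L}^L\Bigl(F(v)-\frac12(v')^2\Bigr)\,d\xi+Ce^{-L}\Bigr\}\,.$$
In view of \eqref{eq:Ephi}, we can fix $L$ so large that for all large $R$,
$$k(r_+)<-2\,,\quad U'(r_+)<0\,,\quad U(r_+)^{p-1}\le R/8\,.$$
\par
Let $J$ be the maximal subinterval of $[r_+,R+1]$ starting at $r_+$ on which
$k<-2$ and $U'<0$. On $J$ we have $U^{p-1}\le R/8$, $|m|\lesssim R^{1-\al/2}$ and
$U\le2\max\{|W|,|m|\}/r$. If $|W|\ge|m|$, then $2rF(U)\le W^2/(p+1)$. Otherwise
$rF(U)\lesssim R^{-\al}$. Thus $2rF(U)\le W^2/4+1$, and \eqref{eq:k} gives
\begin{equation}
\label{eq:descent}
r\left\{\tfrac12(U')^2-F(U)\right\}=\tfrac12W^2-2rF(U)-k-\al UU'
\ge\tfrac14W^2+1\quad\text{on $J$.}
\end{equation}
Hence $k$ decreases and $U'$ stays away from $0$, so that $J=[r_+,R+1]$.
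By \eqref{eq:descent},
$$-W'=-rU'-\al U\gtrsim\sqrt R\,(1+|W|)\quad\text{on $J$.}$$
Therefore $\int_J|W'|(1+|W|)^{-1}\,dr\gtrsim\sqrt R$. But $W$ is monotone and
$|W|\le rU+|m|\lesssim R^2$ on $J$, so this integral is $O(\log R)$. This is a
contradiction.
\end{proof}

\section{The shooting argument}
\label{sec:shoot}
In this section, we show that a profile appears whenever the first zero escapes
to infinity.
\begin{prp}
\label{prop:end}
Let $A_*$ be the right end point of a connected component of $\mZ$. Then
$A_*\in\mS$.
\end{prp}
\begin{proof}
By Lemma~\ref{lem:large} and Corollary~\ref{cor:open}, $A_*$ is finite and
$U_*:=U_{A_*}$ is positive on $\R$. Hence $z(A)\to\infty$ as $A\uparrow A_*$.
By Proposition~\ref{prop:zero}, there are $r_0\ge0$ and an interval
$I=(A_*-\delta,A_*)\subset\mZ$ such that $z(A)>r_0$ for $A\in I$ and $m(r_0)>0$ for
$A\in I\cup\{A_*\}$.
\par
First we show that there exists $R\ge r_0$ such that for every $A\in I$, all zeros
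of $U_A'$ in $[R,z(A)]$ are simple. Otherwise there are $A_j\in I$ and
$R_j\to\infty$ such that $R_j<z(A_j)$ and $U=U_{A_j}$ satisfies
$U'(R_j)=U''(R_j)=0$. Since $A_j\in\mZ$, Lemmas~\ref{lem:trap} and \ref{lem:rest}
allow us to assume \eqref{eq:saddle}. Fix $L>0$ with $\al L^3>24$ and let $j$ be
large. We solve
\begin{equation}
\label{eq:third}
U'''=\al U+(r-f'(U))U'
\end{equation}
backward from $R_j$ over $[R_j-2L,R_j]$. Just to the left of $R_j$ we have $U'>0$.
As long as $U'\ge0$, we have $U\le U(R_j)$ and $r>f'(U)$, so that
$U'''\ge\al U>0$. It follows that $U'>0$ and $U''<0$ on all of $[R_j-2L,R_j)$.
Being positive and concave there, $U$ is at least $U(R_j)/2$ on $[R_j-L,R_j]$.
Taylor's formula now gives $U(R_j-L)\le(1-\al L^3/12)U(R_j)<0$, which is absurd.
\par
Increasing $R$ and shrinking $I$, we may assume that $U_A'(R)\ne0$ and $z(A)>R$ for
$A\in I$. By Corollary~\ref{cor:open}, the number of zeros of $U_A'$ in $[R,z(A)]$
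is then locally constant, and hence constant, on $I$. Letting $A\uparrow A_*$, we
see that $U_*'$ changes sign only finitely often on $[R,\infty)$. So $U_*$ is
monotone for large $r$. If it is nonincreasing, then it is bounded and $A_*\in\mS$.
\par
It remains to exclude that $U=U_*$ is nondecreasing for large $r$. In that case
$U(r)^{p-1}\le r+11$ for large $r$. Otherwise \eqref{eq:Wm} and $m>0$ would give
$U''\le-10U$ on $[r,r+1]$, and $U$ would have a zero by Sturm's comparison theorem.
Thus
\begin{equation}
\label{eq:poly}
1\lesssim U(r)\lesssim r^{\al/2}\quad\text{for large $r$.}
\end{equation}
Hence there is $s_j\in[j,j+1]$ with $U'(s_j)\le b_j:=Cj^{\al/2}$. Since $U'\ge0$,
the function $U'(r)+2b_j(r-s_j)^2$ attains its minimum over $[s_j-1,s_j+1]$ at an
interior point $R_j$, where $0\le U'\le b_j$ and $|U''|\le4b_j$. So
Lemma~\ref{lem:rest} applies.
\par
If $U_*$ satisfies the open condition \eqref{eq:trap} at some $R_j$, then so does
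$U_A$ for $A\in I$ close to $A_*$. By Lemma~\ref{lem:trap}, this contradicts
$R_j<z(A)<\infty$. If \eqref{eq:saddle} holds, then $r>f'(U)$ on
$[\kappa R_j,R_j]$ for some $\kappa\in(0,1)$ and all large $j$, and
$U'''\ge\al U$ there by \eqref{eq:third}. For $[s,s+L]\subset[\kappa R_j,R_j]$, we
expand $U'$ at the midpoint and obtain
$$U(s+L)-U(s)\ge LU'(s+L/2)+\frac{\al L^3}{24}U(s)\ge U(s)\,.$$
So $U(R_j)/U(\kappa R_j)$ grows exponentially in $R_j$, contrary to \eqref{eq:poly}.
\end{proof}

\section{The linearized flow around self-similar solutions}
\label{sec:linear}
We now return to \eqref{eq:gKdV} with either choice of $f$. In this section, we
regard a profile as a fixed point of a $C^1$-mapping on $X$ and locate the spectrum
of its derivative. For $0<T\le1$, let $Y_T$ be the space of $u\in C([0,T];X)$ for
which
$$\|u\|_{Y_T}=\|u\|_{L^\infty_tX}+\|\pd_x^2u\|_{L^\infty_xL^2_t}
+\|\pd_xu\|_{L^4_tL^\infty_x}+\|u\|_{L^{2(p-1)}_xL^\infty_t}$$
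is finite. The following lemma is proved by the method of \cite{KPV2}.
\begin{lmm}
\label{lem:lwp}
For $u_0\in X$, there exist $T>0$ depending only on $\|u_0\|_X$ and a unique
solution $u\in Y_T$ of
$$u(t)=e^{-t\pd_x^3}u_0-\int_0^te^{-(t-s)\pd_x^3}\pd_xf(u(s))\,ds\,.$$
It satisfies $u-u_0\in C([0,T];H^1(\R))$. If $T\le1$ and $\bar u\in Y_T$ is any
solution, then $u_0\mapsto u$ is a $C^1$-mapping from a neighborhood of $\bar u(0)$
in $X$ to $Y_T$.
\end{lmm}
\begin{proof}
We claim that
\begin{equation}
\label{eq:nl}
\|\pd_x(f''(u)v_1v_2)\|_{L^2_tH^1_x}
\lesssim\|u\|_{Y_T}^{p-2}\|v_1\|_{Y_T}\|v_2\|_{Y_T}\,.
\end{equation}
Use the Leibniz rule and $|f^{(j)}(u)|\lesssim|u|^{p-j}$ for $j\le4$. A second
derivative is estimated in $L^\infty_xL^2_t$. It is multiplied by undifferentiated
factors of total degree $p-1$, whose product lies in $L^2_xL^\infty_t$. In the other
terms, one first derivative is estimated in $L^\infty_tL^2_x$, another (if any) in
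$L^4_tL^\infty_x$, and the remaining factors in $L^\infty$. This proves
\eqref{eq:nl}.
\par
By \eqref{eq:nl} and Taylor's formula, $u\mapsto\pd_xf(u)$ is a $C^1$-mapping from
$Y_T$ to $L^2_tH^1_x$ whose derivative is bounded on bounded sets. Thanks to the
factor $T^{1/2}$ in Lemma~\ref{lem:airy}, the contraction principle and the
implicit function theorem give all the assertions for small $T$. The general case
follows by subdividing $[0,T]$.
\end{proof}
\begin{rem}
For $u_0\in H^1(\R)$ this is the usual $H^1$-solution. Indeed, solutions in
$C([0,T];H^1(\R))$ with $\pd_xu\in L^1_tL^\infty_x$ are unique, by the $L^2$-energy
estimate for their difference.
\end{rem}

Let $V$ be as in Theorem~\ref{thm:3}, and let $S(t,x)$ be the solution
\eqref{eq:ss} with $\ell(t)=(1-3t)^{1/3}$. By \eqref{eq:Vdecay}, we have $S\in Y_T$
for every $T<1/3$. Let $D_\lambda u=\lambda^\al u(\lambda\,\cdot)$. Then
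$$\|D_\lambda u\|_X\le\lambda^{\al-1/(p+1)}\|u\|_X\quad\text{for $0<\lambda\le1$,}$$
and the exponent is positive. By Lemma~\ref{lem:airy}, we can fix $\lambda\in(0,1)$
so small that
\begin{equation}
\label{eq:free}
\|D_\lambda e^{-t\pd_x^3}u\|_X\le\tfrac12\|u\|_X\quad\text{for $0\le t\le1$.}
\end{equation}
Let $t_n=(1-\lambda^{3n})/3$ and $\Phi(u_0)=D_\lambda u(t_1)$, where $u$ is the
solution with $u(0)=u_0$. By Lemma~\ref{lem:lwp}, $\Phi$ is a $C^1$-mapping from a
neighborhood of $V$ to $X$, and $\Phi(V)=V$. Let $\mL=\Phi'(V)$.

\begin{prp}
\label{prop:spec}
There exists $\rho\in(0,1)$ such that the spectrum of $\mL$ in $\{|z|\ge\rho\}$
consists of finitely many eigenvalues of finite algebraic multiplicity, all of which
satisfy $|z|\ge1$.
\end{prp}
\begin{proof}
For $\|v_0\|_X\le1$, let $v$ be the derivative of the flow at $V$ in the direction
$v_0$. Then $\|v\|_{Y_{t_1}}\lesssim1$ and
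$$\mL v_0=D_\lambda e^{-t_1\pd_x^3}(v_0-\mK v_0)\,,\quad
\mK v_0=\int_0^{t_1}e^{s\pd_x^3}g(s)\,ds\,,\quad g=\pd_x(f'(S)v)\,.$$
For $j\le2$, we have $|\pd_x^jf'(S)|\lesssim\la x\ra^{-2}$ by \eqref{eq:Vdecay}, and
$\|\pd_x^jv\|_{L^\infty_xL^2_t}\lesssim1$. Hence
$$\|\la x\ra^{1/2}g\|_{L^1_xL^2_t}+\|\pd_xg\|_{L^1_xL^2_t}\lesssim1\,.$$
By the first bound, the Fourier transforms of $\mK v_0$ are uniformly bounded and
equicontinuous on compact sets. By the second bound and the dual of the first
estimate in \eqref{eq:KPV}, we have $\|\pd_x^2\mK v_0\|_{L^2}\lesssim1$. So
$\mK:X\to H^1(\R)$ is compact by the Arzel\`a--Ascoli theorem.
\par
By \eqref{eq:free}, $\mL$ is the sum of a compact operator and an operator of norm at
most $1/2$. The analytic Fredholm theorem shows that its spectrum in $\{|z|>1/2\}$
consists of isolated eigenvalues of finite algebraic multiplicity. It remains to
take $\rho$ close to $1$.
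\end{proof}

\section{Proof of Theorems~\ref{thm:1}, \ref{thm:2} and \ref{thm:3}}
\label{sec:thms}
\begin{proof}[Proof of Theorem~\ref{thm:2}]
Recall that $0\in\mS$. Suppose that $\mS$ has a largest element $B$.
By Proposition~\ref{prop:peak}, an interval $(B,B+\delta)$ is contained in $\mZ$.
By Proposition~\ref{prop:end}, the right end point of the component of $\mZ$
containing this interval belongs to $\mS$. This contradicts the choice of $B$.
Hence $\mS$ is infinite.
\par
For $A\in\mS\setminus\{0\}$, the function $V(y)=U_A(-y)$ is a positive, and hence
smooth, solution of \eqref{eq:V}. It has the required behavior at $\pm\infty$ by
Lemmas~\ref{lem:UA} and \ref{lem:profile}, and different $A$ give different
solutions. Finally, $k(r)\to0$ as $r\to\pm\infty$, so that $E(V)=0$ by
\eqref{eq:laws}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $P$ be the spectral projection of $\mL$ associated with $\{|z|\ge1\}$, and let
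$Q=I-P$. The projection $P$ is real and has finite rank.
By Proposition~\ref{prop:spec}, there are $\rho_1<\rho<\rho_2<1$ such that
$$\|\mL^nQ\|\lesssim\rho_1^n\,,\quad \|\mL^{-n}P\|\lesssim\rho_2^{-n}
\quad\text{for $n\ge0$,}$$
where $\mL^{-1}$ is the inverse on $PX$. Let $N(w)=\Phi(V+w)-V-\mL w$. Following
Irwin (\cite{Ir}), we consider for $\xi\in QX$ the system
\begin{equation}
\label{eq:LP}
w_n=\mL^n\xi+\sum_{j=0}^{n-1}\mL^{n-1-j}QN(w_j)
-\sum_{j=n}^\infty\mL^{n-1-j}PN(w_j)\,,\quad n\ge0\,,
\end{equation}
in the space of sequences with the norm $\sup_n\rho^{-n}\|w_n\|_X$. The two sums
define a $C^1$-mapping near the origin of this space, which vanishes at the origin
together with its derivative. By the implicit function theorem, \eqref{eq:LP} has a
solution for small $\xi$ which is $C^1$ in $\xi$. It satisfies
$$V+w_{n+1}=\Phi(V+w_n)\,,\quad \|w_n\|_X\lesssim\rho^n\|\xi\|_X\,,\quad
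w_0=\xi+\gamma(\xi)\,,$$
where $\gamma$ is a $C^1$-mapping into $PX$ with $\gamma(0)=0$ and $\gamma'(0)=0$.
\par
Since $C_0^\infty(\R)$ is dense in $X$, it has a subspace $Z$ such that $P:Z\to PX$
is an isomorphism. By the implicit function theorem again, the equation
$$P(v_0+\zeta)=\gamma\bigl(Q(v_0+\zeta)\bigr)$$
has a $C^1$-solution $\zeta=\zeta(v_0)\in Z$ for small $v_0$, with $\zeta(0)=0$.
For $\xi=Q(v_0+\zeta(v_0))$, we then have $w_0=v_0+\zeta(v_0)$ and
$\|w_n\|_X\lesssim\rho^n\|v_0\|_X$.
\par
Let $u_n$ be the solution on $[0,t_1]$ with $u_n(0)=V+w_n$. By the scaling
invariance, the solution $u$ with $u(0)=V+w_0$ exists on
$\bigcup_n[t_n,t_{n+1}]=[0,1/3)$ and satisfies
$D_{\lambda^n}u(t_n+\lambda^{3n}s)=u_n(s)$ for $s\in[0,t_1]$. For
$t=t_n+\lambda^{3n}s$, we have $\ell(t)=\lambda^n\ell(s)$. Hence by
Lemma~\ref{lem:lwp},
$$\|D_{\ell(t)}u(t)-V\|_X=\|D_{\ell(s)}(u_n(s)-S(s))\|_X
\lesssim\|w_n\|_X\lesssim\rho^n\|v_0\|_X\,.$$
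This is \eqref{eq:conv}, with $b$ defined by $\lambda^b=\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $V$ be one of the profiles of Theorem~\ref{thm:2}, and let $\delta$ and $\zeta$
be as in Theorem~\ref{thm:3}. Choose $V_0\in C_0^\infty(\R)$ with
$\|V_0-V\|_X<\delta/2$. For small $\mu>0$, we have $\|D_\mu u_0\|_X<\delta/2$. Let
$$v_0=V_0-V+D_\mu u_0\,,\quad \psi=D_{1/\mu}\bigl(V_0+\zeta(v_0)\bigr)\,.$$
As $\mu\to0$, the function $V_0+\zeta(v_0)$ stays bounded in a fixed finite
dimensional subspace of $C_0^\infty(\R)$. Hence $\psi$ is supported in
$\{|x|\lesssim\mu\}$ and $\|\psi\|_{H^s}\lesssim\mu^{1/2-\al-s}$.
\par
We have $D_\mu(u_0+\psi)=V+v_0+\zeta(v_0)$. By Theorem~\ref{thm:3} and the scaling
invariance, the solution with $u(0)=u_0+\psi$ exists on $[0,T)$ with $T=\mu^3/3$.
It belongs to $C([0,T);H^1(\R))$ by Lemma~\ref{lem:lwp}. Moreover,
$D_{\ell(t)}u(t)\to V$ in $X$ as $t\uparrow T$, where $\ell(t)=\{3(T-t)\}^{1/3}$.
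Therefore
$$\ell(t)^{\al+1/2}\|\pd_xu(t)\|_{L^2}\to\|V'\|_{L^2}\,,\quad
\ell(t)^\al\|u(t)\|_{L^\infty}\to\|V\|_{L^\infty}\,.$$
Taking $\mu$ small, we obtain the theorem.
\end{proof}

\section{Appendix: Linear estimates}
\label{sec:ap}
We collect here two linear estimates used above.
\begin{lmm}
\label{lem:max}
Suppose that $-g''+bg=\phi$ and $b\ge b_0>0$ on $[r_1,r_2]$, where $b_0$ is a
constant. Then for $r\in[r_1,r_2]$,
$$|g(r)|\le\frac{\sup|\phi|}{b_0}+|g(r_1)|e^{-\sqrt{b_0}(r-r_1)}
+|g(r_2)|e^{-\sqrt{b_0}(r_2-r)}\,.$$
\end{lmm}
\begin{proof}
The right hand side $\bar g$ satisfies $-\bar g''+b\bar g\ge\sup|\phi|$, and
$\bar g\ge|g|$ at both end points. Apply the maximum principle to $\bar g\pm g$.
\end{proof}

\begin{lmm}
\label{lem:airy}
Uniformly for $0<T\le1$,
$$\|e^{-t\pd_x^3}u_0\|_{Y_T}\lesssim\|u_0\|_X\,,\quad
\Bigl\|\int_0^te^{-(t-s)\pd_x^3}g(s)\,ds\Bigr\|_{Y_T}
\lesssim T^{1/2}\|g\|_{L^2_tH^1_x}\,.$$
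Moreover, $e^{-t\pd_x^3}u_0-u_0\in C([0,T];H^1(\R))$ for $u_0\in X$.
\end{lmm}
\begin{proof}
We use the following estimates on $\R_t\times\R_x$ (see \cite{KPV1,KPV2}):
\begin{equation}
\label{eq:KPV}
\begin{gathered}
\|\pd_xe^{-t\pd_x^3}g\|_{L^\infty_xL^2_t}\lesssim\|g\|_{L^2}\,,\quad
\||\pd_x|^{1/4}e^{-t\pd_x^3}g\|_{L^4_tL^\infty_x}\lesssim\|g\|_{L^2}\,,\\
\|e^{-t\pd_x^3}g\|_{L^4_xL^\infty_t}\lesssim\||\pd_x|^{1/4}g\|_{L^2}\,.
\end{gathered}
\end{equation}
The function $e^{-t\pd_x^3}u_0-u_0$ is obtained from $\pd_xu_0\in L^2$ by the
multiplier $(e^{it\xi^3}-1)/(i\xi)$, which is $O(\la\xi\ra^{-1})$ for $|t|\le1$.
This gives the last assertion and the bound in $C([0,T];X)$. The second and third
norms of $Y_T$ are bounded by the first line of \eqref{eq:KPV}, together with
Bernstein's inequality for the low frequencies.
\par
For the last norm, write $u_0=u_1+u_2$, where $u_1$ is a fixed mollification of
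$u_0$. Then
$$\|u_1\|_{L^{2(p-1)}}+\|\pd_x^3u_1\|_{H^1}+\|u_2\|_{H^1}\lesssim\|u_0\|_X\,,\quad
e^{-t\pd_x^3}u_1=u_1-\int_0^te^{-s\pd_x^3}\pd_x^3u_1\,ds\,.$$
So it suffices to treat data in $H^1(\R)$. For these we interpolate the last estimate
of \eqref{eq:KPV} with the $L^\infty$-bound. The inhomogeneous estimate follows from
the homogeneous one by Minkowski's inequality.
\end{proof}

\end{document}
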